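# The Dancer–Fučík spectrum has dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every smooth bounded domain the Dancer–Fučík spectrum of the Dirichlet Laplacian has Hausdorff dimension one. In particular it has measure zero and is nowhere dense. This solves Dancer's open set problem for jumping nonlinearities on smooth domains. The same holds for all fractional Laplacians. For general superposition operators of mixed order, we prove the dimension bound for the part of the spectrum whose eigenfunctions satisfy a sublevel estimate.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^N$, $N\ge2$, is a bounded connected open set with $C^\infty$ boundary. The Dancer–Fučík spectrum $\Sigma$ of an operator $A$ is the set of $(a,b)\in\mathbb R^2$ for which

$$Au=bu^+-au^-\ \text{ in }\Omega,\qquad u=0\ \text{ outside }\Omega \tag{1.1}$$

has a nonzero weak solution. It is the resonance set for problems with jumping nonlinearities.

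### Previous results

The spectrum was introduced by Fučík [F] and Dancer [D1]. On an interval it is an explicit union of curves. For $A=-\Delta$ and $N\ge2$, it is closed and contains the lines $a=\lambda_1$ and $b=\lambda_1$. It also contains a first nontrivial curve [FG] and infinitely many further curves [MP]. Its structure near the diagonal is understood under nondegeneracy assumptions [BFS].

Schechter [S] constructed minimal and maximal curves of $\Sigma$ through each point $(\lambda_l,\lambda_l)$; see [PS] for the abstract theory. Dipierro, Perera, Sportelli and Valdinoci [DPSV] base their existence theory for the operators

$$A_\mu=\int_{[0,1]}(-\Delta)^s\,d\mu(s)$$

on these curves. As they note, points between the two curves "may or may not" belong to $\Sigma$. The same gap appears in the recent work [AMP].

Dancer's *open set problem* asks whether $\Sigma$ can contain an open set. Dancer [D2] excluded this for generic domains. Arias, Campos, Cuesta and Gossez [ACCG] proved that a functional version of the spectrum has empty interior. Neither result decides the question on a given domain, and to our knowledge it has remained open.

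### New results

**Theorem 1.** *Let $A=(-\Delta)^s$ with $0<s\le1$. For all $R,\eta>0$ there is $C$ such that, for all $\beta_0\in\mathbb R$ and $0<\varepsilon<1$, the set*

$$\Sigma\cap[-R,R]^2\cap\{|\tfrac12(b-a)-\beta_0|\le\varepsilon\}$$

*can be covered by $C\varepsilon^{-\eta}$ discs of radius $\varepsilon$. Consequently:*

1. *$\Sigma$ has Hausdorff dimension one, and its bounded parts have upper box dimension at most one.*
2. *$\Sigma$ has Lebesgue measure zero and is nowhere dense.*
3. *$\Sigma$ meets every line parallel to the diagonal in a set of Hausdorff dimension zero.*

The dimension is optimal, since $\Sigma$ contains lines. Thus the nonresonance hypothesis $(a,b)\notin\Sigma$ holds on an open dense set of full measure, including between the minimal and maximal curves.

The main part of the proof works for all the operators of [DPSV]. Write $[u]_s=\|(-\Delta)^{s/2}u\|_{L^2(\mathbb R^N)}$. Let $\mu$ be a finite signed measure with $|\mu|((0,1])>0$, and assume that for some $c>0$

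$$\int[u]_s^2\,d\mu\ \ge\ c\int[u]_s^2\,d|\mu| \tag{1.2}$$

whenever $u$ vanishes outside $\Omega$ and the right side is finite. This holds if $\mu\ge0$. By [DPSV, Proposition 2.3] it also holds for the signed measures considered there.

**Theorem 2.** *Let $A=A_\mu$ satisfy (1.2), and let $j\ge1$. Let $\Sigma_j$ be the set of $(a,b)\in[-j,j]^2$ for which (1.1) has a solution with $\|u\|_{L^2}=1$ and*

$$|\{x\in\Omega:|u(x)|\le\delta\}|\le j\,\delta^{1/j}\qquad(0<\delta<1). \tag{1.3}$$

*Then the covering estimate of Theorem 1 holds for $\Sigma_j$. In particular, the pairs $(a,b)$ admitting a solution with $|u|^{-\gamma}\in L^1(\Omega)$ for some $\gamma>0$ form a set of Hausdorff dimension at most one.*

Theorem 1 follows by proving (1.3) for all normalized solutions when $A=(-\Delta)^s$. We do not prove (1.3) for general $\mu$, and we do not claim that $\Sigma$ is a countable union of curves.

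### Method

Put $\lambda=(a+b)/2$ and $\beta=(b-a)/2$, so that

$$bu^+-au^-=f_{\lambda,\beta}(u):=\lambda u+\beta|u|.$$

For fixed $\beta$, the admissible $\lambda$ are the critical values of a Rayleigh quotient. A priori this quotient is only $C^{1,1}$, so Sard's theorem does not apply. Section 7 shows that compactness and variational structure alone cannot give the result.

Following Yomdin's approach to Sard's theorem [Y], we replace smoothness by approximation with semialgebraic functions of low complexity. We introduce a class of *tame* functions that is stable under positive parts, integration and the Green operator. A local iteration shows that solutions are tame. A Newton iteration then gives tame approximations, of arbitrarily high order, to the Lyapunov–Schmidt equations.

### Notation

The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$, and operator norms are taken on $L^2$. Functions are extended by zero outside their domains. Constants never depend on $\varepsilon$ or on the particular member of a family. We take $\eta\le1$, and $\varepsilon$ small whenever convenient.

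Let $\mathcal X$ be the Hilbert space of functions vanishing outside $\Omega$ with finite norm $(\int[u]_s^2\,d|\mu|)^{1/2}$. Let $\mathcal E$ be the bilinear form of $A_\mu$. The space $\mathcal X$ embeds compactly in $L^2$ and continuously in some $L^p$ with $p>2$ [DPSV, Section 2]. Hence $G=A_\mu^{-1}$ is compact, self-adjoint and positive definite on $L^2(\Omega)$. By Hölder's inequality there is $\alpha\in(0,1)$ such that, for measurable $Z$,

$$\|1_ZG\|=\|G1_Z\|\le C|Z|^\alpha. \tag{1.4}$$

## 2. Tame families

Given finitely many polynomials, a *sign class* is a nonempty set obtained by prescribing the sign ($+$, $0$ or $-$) of each. We use two classical facts.

* $M$ polynomials of degree at most $r$ on $\mathbb R^n$ have at most $C(n,r)M^n$ sign classes [PR].
* A nonzero polynomial $P$ of degree at most $r$ on $[0,1]^n$ satisfies the Remez inequality $|\{|P|\le\theta\sup|P|\}|\le C(n)\theta^{1/r}$ [BG].

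### 2.1. Three lemmas on polynomials

**Lemma 2.1.** *Given $n,r,R,\eta$, there are $r',C$ with the following property. Let $P(t,x)$ be a nonzero polynomial of degree at most $r$ on $\mathbb R^n\times\mathbb R$, and let $0<\varepsilon<1$. Then there exist*

* *a list of at most $C\varepsilon^{-\eta}$ polynomials $q(t)$ of degree at most $r'$, and*
* *a set $Y\subset[0,1]^n$ with $|Y|\ge1-C\varepsilon$, defined by at most $C$ polynomial inequalities of degree at most $r'$,*

*such that for $t\in Y$ we have $P(t,\cdot)\not\equiv0$, and each zero of $P(t,\cdot)$ in $[-R,R]$ is within $\varepsilon$ of some $q(t)$.*

*Proof.* Normalize the coefficient vector of $P$ to have length one. Let $\nu(t)$ be the sum of the squares of the coefficients of $p=P(t,\cdot)$. By the Remez inequality, $\nu>\varepsilon^{2r}$ outside a set of measure $C\varepsilon$. This settles the case $\deg_xP=0$.

We use induction on $\deg_xP$. Apply the lemma to $\partial_xP$, and to $\partial_x^2P$ if it is nonzero, with parameters $R+1$, $\eta/8$ and $\varepsilon^2$. Let $Y$ be the intersection of the resulting sets with $\{\nu>\varepsilon^{2r}\}$. We include the resulting $C\varepsilon^{-\eta/4}$ "old" polynomials in our list.

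Let $t\in Y$ and $p(\xi)=0$ with $|\xi|\le R$. Let $\rho$ be the minimum of $1$ and the distance from $\xi$ to the real zeros of $p'$ and $p''$; ignore $p''$ if $\deg_xP=1$. If $\rho\le\varepsilon/2$, an old polynomial approximates $\xi$. Assume therefore that $\rho>\varepsilon/2$.

On $I=(\xi-\rho,\xi+\rho)$ the function $|p'|$ is monotone, so it is bounded by $|p'(\xi)|$ on one half of $I$. Equivalence of norms on polynomials gives

$$\rho\sup_I|p''|\le C|p'(\xi)|,\qquad \sup_{[-R-1,R+1]}|p'|\le C\rho^{-r}|p'(\xi)|. \tag{2.1}$$

Since $p(\xi)=0$ and $\nu(t)>\varepsilon^{2r}$, it follows that $C^{-1}\varepsilon^{2r}\le|p'(\xi)|\le C$.

Put $\delta=\varepsilon^{\eta/4}$. Let $\Lambda$ consist of the numbers $\pm(1+\delta)^i$, $i\in\mathbb Z$, with modulus in $[\varepsilon^{3r},\varepsilon^{-3r}]$. It has at most $C\delta^{-1}\log(1/\varepsilon)$ elements. Choose $c\in\Lambda$ with $|1-cp'(\xi)|\le\delta$.

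Next choose $x_0$ with $|x_0-\xi|\le3\delta\rho$. If $\rho<1$, we can take $x_0=q(t)+h$ with $q$ old and $h\in\Lambda$. If $\rho=1$, we take $x_0\in\delta\mathbb Z\cap[-R,R]$.

The map $x\mapsto x-cP(t,x)$ fixes $\xi$. By (2.1), its derivative is $O(\delta)$ on $|x-\xi|\le3\delta\rho$. After $m=\lceil8/\eta\rceil$ iterations starting at $x_0$, we are within $(C\delta)^m\le\varepsilon$ of $\xi$. This iterate is a polynomial in $t$ of bounded degree. All choices of $c$ and $x_0$ together give at most $C\varepsilon^{-\eta}$ polynomials. ∎

Define *cells of degree at most $r$* recursively. The only cell in dimension zero is the point. A cell in $(0,1)^n$ is a set

$$\{(t,x):t\in D,\ q(t)<x<q^*(t)\},$$

where $D$ is such a cell in $(0,1)^{n-1}$, and $q,q^*$ are polynomials of degree at most $r$ with $0\le q<q^*\le1$ on $D$. Cells in other boxes are defined by rescaling.

A cell is the image of $(0,1)^n$ under a polynomial map of bounded degree with values in the unit cube. The derivative of this map is bounded by equivalence of norms. Hence

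$$\text{any two points of a cell are joined in it by a path of length at most }C(n,r). \tag{2.2}$$

The next lemma is an approximate form of cylindrical algebraic decomposition.

**Lemma 2.2.** *For each $n$ there is $k_n$ such that, for all $r,\eta$, there are $r',C$ with the following property. Given $M\ge1$ polynomials of degree at most $r$ and $0<\varepsilon<1$, one can cover $(0,1)^n$, up to measure $C\varepsilon$, by at most $C(M\varepsilon^{-\eta})^{k_n}$ disjoint cells of degree at most $r'$, each contained in one sign class.*

*Proof.* We use induction on $n$, with $k_0=0$. Discard zero polynomials. Apply Lemma 2.1 to the others, in the last variable, with accuracy $\sigma=(\varepsilon/M)^2$ and exponent $\eta/2$. The lists contain $L\le CM^2\varepsilon^{-\eta}$ polynomials $q$ in total, so $L\sigma\le C\varepsilon$. The intersection $Y_0$ of the sets $Y$ has complement of measure at most $C\varepsilon$.

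Call $0$, $1$ and all $q\pm\sigma$ *nodes*. Apply the induction hypothesis to all differences of nodes and to the polynomials defining $Y_0$. Keep the cells $D$ contained in $Y_0$; the others are disjoint from it.

Over each $D$ the nodes have a fixed order, so they cut $D\times(0,1)$ into cells. Discard those lying in some strip $|x-q(t)|\le\sigma$. Their total measure is at most $2L\sigma$. The remaining cells are connected and contain no zero of the given polynomials. The count holds with $k_n=4k_{n-1}+2$. ∎

**Lemma 2.3.** *Given $M$ polynomials of degree at most $r$, a box $Q\subset\mathbb R^n$ and $\sigma>0$, there is $W\subset Q$ with $|Q\setminus W|\le CM\sigma$ such that each ball $B(t,\sigma)$, $t\in W$, lies in one sign class. The set $W$ is defined by at most $CM$ polynomial inequalities of degree at most $2r$. Here $C=C(n,r,Q)$.*

*Proof.* For each given $P$, each nonzero derivative $P_1=\partial^\gamma P$ with $|\gamma|\ge0$, and each $i$, require $2n\sigma|\partial_iP_1|<|P_1|$. On almost every line in the $i$-th direction, this can fail only within distance $2nr\sigma$ of a complex root of $P_1$. This gives the measure bound.

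On $W$ we have $|\partial^\gamma P|\le(2n\sigma)^{-|\gamma|}|P|$. Taylor's formula then gives $|P(t+h)-P(t)|\le(e^{1/2}-1)|P(t)|$ for $|h|\le\sigma$. ∎

### 2.2. The calculus

An *$(r,M)$-spline* is a function on $\mathbb R^n$ that is a polynomial of degree at most $r$ on each sign class of a collection of at most $M$ polynomials of degree at most $r$. We call the members of this collection its *cuts*. Splines need not be continuous.

**Definition.** A bounded family $\mathcal F\subset L^2(\mathbb R^n)$, supported in a common box, is *tame* if for every $\eta>0$ there are $r,\varepsilon_0$ such that, for all $f\in\mathcal F$ and $\varepsilon<\varepsilon_0$, some $(r,\varepsilon^{-\eta})$-spline $g$ satisfies

$$\|f-g\|\le\varepsilon,\qquad \sup|g|\le\varepsilon^{-r}.$$

We may take $g$ supported in the box. Replacing $(\varepsilon,\eta)$ by $(\varepsilon^K,\eta/K)$ gives accuracy $\varepsilon^K$, for any fixed $K$, with the same number of cuts. Conversely, to prove tameness it suffices to obtain accuracy $C\varepsilon$ with $C\varepsilon^{-k\eta}$ cuts, provided $k$ is independent of $\eta$.

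Uniformly bounded $(r,r)$-splines on a box, with $r$ fixed, form a tame family. So does a bounded subset of $C^\infty$ of a closed box, by Taylor expansion on a grid of mesh $\varepsilon^\eta$. For $n=0$, every bounded family is tame.

**Proposition 2.4.**

**(a)** *Tameness is preserved by sums of two families, by bounded scalar multiples, by $f\mapsto f^+$, and by multiplication by a tame family that is bounded in $L^\infty$.*

**(b)** *If $f(t,y)$ and $h(x,y)$ range over tame families, so does $(t,x)\mapsto\int f(t,y)h(x,y)\,dy$. Any of the three groups of variables may be absent.*

**(c)** *Let $\kappa:U\to U'$ be a smooth diffeomorphism. If $\mathcal F$ is tame and supported in a fixed compact subset of $U'$, then $\{f\circ\kappa:f\in\mathcal F\}$ is tame.*

**(d)** *Let $\mathcal F$ be bounded and supported in a box. Suppose that for each $\eta$ there are $K$ and a tame family $\mathcal F_\eta$ such that, for small $\varepsilon$, each $f\in\mathcal F$ is within $C\varepsilon$ of a linear combination of at most $C\varepsilon^{-\eta}$ members of $\mathcal F_\eta$, with coefficients bounded by $\varepsilon^{-K}$. Then $\mathcal F$ is tame.*

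*Proof.* (a) For sums and products of splines, combine the cuts. To form $g^+$, add the at most $CM^n$ polynomial pieces of $g$ as cuts. To approximate $fh$ with $h$ bounded, first approximate $f$ by $g$, and then approximate $h$ to accuracy $\varepsilon/(1+\sup|g|)$.

(b) The bilinear map is bounded in $L^2$, so we may replace $f$ and $h$ by spline approximations. Let $g(t,x,y)$ be their product. Apply Lemma 2.2 to its cuts, with the $y$-variables last, accuracy $\varepsilon^K$ and exponent $\eta/K$. For large $K$, the function $g$ is within $\varepsilon$ of $\sum_D1_DP_D$, where $P_D$ is its polynomial piece on the cell $D$. There are at most $C\varepsilon^{-k\eta}$ terms, with $k$ depending only on the dimension. The $y$-integral of each term is a polynomial of bounded degree times the indicator of a lower-dimensional cell. The sum of these integrals is the required spline.

(c) Work on a fixed finite union of closed boxes in $U$ containing the supports. Let $g$ approximate $f$. Apply Lemma 2.3 to its cuts, taking for $\sigma$ a power of $\varepsilon$ so high that the exceptional set has measure at most $\varepsilon^{2r+2}$. Piecewise Taylor expansion on a grid of mesh $\varepsilon^\eta$ gives $\tilde\kappa$ with $|\kappa-\tilde\kappa|\le\sigma\varepsilon^{r+1}$.

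If $\kappa(x)\in W$, then $g$ is a polynomial bounded by $\varepsilon^{-r}$ on $B(\kappa(x),\sigma)$. Thus $|g(\kappa(x))-g(\tilde\kappa(x))|\le C\varepsilon$. It follows that $g\circ\tilde\kappa$ approximates $f\circ\kappa$ within $C\varepsilon$. It has at most $C\varepsilon^{-(n+1)\eta}$ cuts.

(d) Approximate each term to accuracy $\varepsilon^{K+2}$ with $\varepsilon^{-\eta}$ cuts. The combination has at most $C\varepsilon^{-2\eta}$ cuts. ∎

## 3. The Green operator

Let $Q$ be a box of parameters $t$, possibly a point. Operators on $L^2(\Omega)$ act on $L^2(Q\times\Omega)$ in the second variable.

Call a bounded family $\mathcal F\subset L^2(Q\times\Omega)$ *weakly tame* if, for every tame $\Psi\subset L^2(\Omega)$, the functions $t\mapsto\langle f(t),\psi\rangle$, with $f\in\mathcal F$ and $\psi\in\Psi$, form a tame family. When $Q$ is a point, every bounded family is weakly tame.

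For a cube $B\subset\mathbb R^N$ of side at most one, put $S_B=1_BG1_{\Omega\setminus2B}$, where $2B$ is the concentric double.

**Proposition 3.1.** *(i) If $\mathcal F$ is tame, then $G\mathcal F$ is tame.*

*(ii) If $\mathcal F$ is weakly tame, then the family of all $S_Bf$, as $B$ and $f\in\mathcal F$ vary, is tame.*

We obtain the necessary estimates for the distribution kernel $G(x,y)$ by changing variables.

**Lemma 3.2.** *Let $\Phi_\tau$, with $\tau$ in a Euclidean ball, be a smooth family of uniformly bi-Lipschitz diffeomorphisms of $\mathbb R^N$ preserving $\Omega$. Suppose that $\operatorname{Lip}(\partial_\tau^\gamma\Phi_\tau)\le C_\gamma$ for all $\gamma$. Then the operator with kernel $G(\Phi_\tau x,\Phi_\tau y)$ is a smooth function of $\tau$ in operator norm. Its derivatives have bounds that depend on the family only through these constants.*

*Proof.* This operator is the solution operator of the form $\mathcal E_\tau(u,v)=\mathcal E(u\circ\Phi_\tau^{-1},v\circ\Phi_\tau^{-1})$ on $\mathcal X$. For $0<s<1$, the change of variables multiplies the Gagliardo kernel by

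$$J_\tau(x)J_\tau(y)\left(\frac{|x-y|}{|\Phi_\tau x-\Phi_\tau y|}\right)^{N+2s},\qquad J_\tau=|\det D\Phi_\tau|.$$

This factor is bounded above and below, and all its $\tau$-derivatives are bounded, uniformly in $x,y,s$. The same holds for the coefficients obtained when $s=0$ and $s=1$. Thus $\mathcal E_\tau$ is a smooth family of bounded forms. It is uniformly coercive by (1.2), so its inverse is smooth with the stated bounds. ∎

A *chart* is a smooth diffeomorphism $\kappa:U\to U'$ of bounded open sets with $\kappa(U\cap\Omega)=U'\cap\{\zeta_N>0\}$. We allow $U$ to be disconnected, so any two points of $\overline\Omega$ lie in a common chart. Choose a finite smooth partition of unity $(\chi_i)$ on $\overline\Omega$ so fine that any two of its supports lie in a common chart.

Fix two such supports and their chart. Choose a finite union of boxes $O\subset\{\zeta_N>0\}$, with $\overline O\subset U'$, containing the image of their parts in $\Omega$. Put

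$$\Gamma(x,y)=G(\kappa^{-1}x,\kappa^{-1}y).$$

The corresponding operator on $L^2(O)$ is symmetric and satisfies (1.4).

**Lemma 3.3.** *The kernel $\Gamma$ is smooth off the diagonal. Let $x,y\in O$, $0<\sigma\le\ell\le|x-y|$ and $\sigma\le\omega:=\min(x_N,y_N)$. Put*

$$h=(\tau_1,\dots,\tau_{N-1},\omega\tau_N),\qquad h'=(\ell\tau'_1,\dots,\ell\tau'_{N-1},\min(\ell,y_N)\tau'_N).$$

*Then, for every $m$, the function $(\tau,\tau')\mapsto\Gamma(x+h,y+h+h')$ has $C^m$ norm at most $C_m\sigma^{-N}$ on a fixed ball about the origin.*

*Proof.* Choose $\chi\in C_c^\infty(U')$ equal to one near $\overline O$. Choose a smooth $\vartheta$ equal to zero on $(-\infty,1/4]$ and to one on $[1/2,\infty)$. For a small fixed $c_0$, choose $\theta\in C_c^\infty(B_{4c_0})$ equal to one on $B_{2c_0}$, and write $\theta_{p,r}(\zeta)=r\theta((\zeta-p)/r)$. Consider the vector fields

$$\begin{aligned}
&\chi e_i\ \ (i<N), &&\omega\,\vartheta(\zeta_N/\omega)\chi e_N;\\
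&\theta_{y,\ell}\,e_i\ \ (i<N), &&\theta_{y,\min(\ell,y_N)}\,e_N;\\
&\theta_{x,\sigma}\,e_i\ \ (i\le N), &&\theta_{y,\sigma}\,e_i\ \ (i\le N).
\end{aligned}$$

They are uniformly bounded, uniformly Lipschitz, and supported in a fixed compact subset of $U'$. Their last components vanish for $\zeta_N\le0$.

Add a small linear combination of these fields to the identity, with coefficients $\tau$, $\tau'$ and $(\varsigma,\varsigma')$ for the three rows. After conjugation by $\kappa$ and extension by the identity, these maps satisfy Lemma 3.2 with uniform constants.

All the fields are constant on $B(x,c_0\sigma)$ and on $B(y,c_0\sigma)$. For $(X,Y)$ in the product of these balls, the deformed kernel is therefore

$$\Gamma(X+h+\sigma\varsigma,\ Y+h+h'+\sigma\varsigma').$$

Consequently, applying any product of $\partial_\tau,\partial_{\tau'},\sigma\partial_X,\sigma\partial_Y$ to $\Gamma(X+h,Y+h+h')$ gives the kernel of a uniformly bounded operator.

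Rescale the balls to radius $c_0$ and multiply the kernel by $\sigma^N$. This preserves operator norms. The kernel of a bounded operator has controlled local $H^{-N}$ norm. Since this applies to all derivatives, Sobolev embedding proves the lemma. ∎

*Proof of Proposition 3.1(i).* By Proposition 2.4(a),(c), it suffices to treat $\Gamma$ on $O$. Let $I=[-\frac12,\frac12]^N$ and

$$\psi(z)=1_I*1_{3I}(z)=\prod_i\min\{1,(2-|z_i|)^+\}.$$

By (1.4) and Cauchy–Schwarz, the operator $\sigma^{-N}\int1_{p+\sigma I}\,\Gamma\,1_{p+3\sigma I}\,dp$ has norm at most $C\sigma^\alpha$. Subtract it from $\Gamma$, and then remove the layers $x_N\le\sigma$ and $y_N\le\sigma$, using (1.4) again. We obtain $\|\Gamma-\Gamma_\sigma\|\le C\sigma^\alpha$, where

$$\Gamma_\sigma(x,y)=\Big(1-\psi\Big(\frac{x-y}\sigma\Big)\Big)1_{Z_\sigma}\Gamma(x,y),\qquad Z_\sigma=\{(x,y)\in O^2:x_N,\ y_N,\ |x-y|>\sigma\}.$$

We claim that the uniformly bounded functions $\sigma^N1_{Z_\sigma}\Gamma$, $0<\sigma<1$, form a tame family. Put $z=y-x$. By symmetry it suffices to treat $z_N>0$.

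Discard the set where one of $x_N,|z_1|,\dots,|z_N|$ is below $\varepsilon^2$. This costs $C\varepsilon$ in $L^2$. With $\delta=\varepsilon^\eta$, cut $x_1,\dots,x_{N-1}$ at the multiples of $\delta$. Cut $x_N,z_1,\dots,z_N$ at the numbers $\pm(1+\delta)^i$ in the remaining range. There are at most $C\delta^{-1}\log(1/\varepsilon)$ cuts.

In each resulting box that meets $Z_\sigma$, choose a base point in $Z_\sigma$ and apply Lemma 3.3 with $\ell=|z|$. Since $\omega=x_N$ and $z_N\le\min(\ell,y_N)$, the whole box corresponds to $|\tau|+|\tau'|\le C\delta$. Taylor expansion gives error $C_m\delta^m$, which is at most $\varepsilon$ for large fixed $m$. This proves the claim.

Hence $\{\sigma^N\Gamma_\sigma\}$ is tame. By Proposition 2.4(b), so is $\{\sigma^N\Gamma_\sigma f:f\in\mathcal F,\ 0<\sigma<1\}$. Take $\sigma=\varepsilon^{1/\alpha}$ and apply Proposition 2.4(d). ∎

*Proof of Proposition 3.1(ii).* We first prove two assertions, uniformly in $B$:

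1. The functions $S_Bv$ with $\|v\|\le1$ form a tame family in $L^2(\Omega)$.
2. For each $\eta$, the operator $S_B$ is within $\varepsilon$ of an operator of rank at most $C\varepsilon^{-\eta}$.

By the partition of unity, it suffices to prove them for $1_E\Gamma1_{E'}$, where $E=O\cap\kappa(B\cap U)$ and $E'=O\cap\kappa(U\setminus2B)$. For some $\ell$ comparable to the side of $B$, we have $\operatorname{dist}(E,E')\ge\ell$ and $\operatorname{diam}E\le C\ell$. The indicators $1_E$ form a tame family, by Proposition 2.4(a),(c).

Put $\sigma=\varepsilon^{2/\alpha}$. If $\ell\le\sigma$, the operator has norm at most $\varepsilon$. Otherwise, at cost $\varepsilon$, restrict $E$ and $E'$ to $\{\zeta_N>\sigma\}$. Let $\delta=\varepsilon^{\eta/(2N)}$. Cut all coordinates at the multiples of $\delta\ell$, and the last coordinate also at the numbers $\sigma(1+\delta)^i$. At most $C\delta^{-N}\log(1/\varepsilon)$ of the resulting boxes $D$ meet $E$.

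Apply Lemma 3.3 with $\tau=0$ and the two variables interchanged. For $\|v\|\le1$, the function $\Gamma1_{E'}v$ is, on $D\cap E$, within $C_m\sigma^{-N}\delta^m$ of a Taylor polynomial of degree less than $m$. This polynomial depends linearly on $v$ and is bounded by $C_m\sigma^{-N}$ on $D$. Taking $m$ large proves assertion 2. It also proves assertion 1, by Proposition 2.4(d) applied to the tame family

$$\{1_{D\cap E}P:\ D\text{ a box},\ \deg P<m,\ \textstyle\sup_D|P|\le1\}.$$

Now choose orthonormal $\psi_k$ with $S_B^*S_B\psi_k=s_k^2\psi_k$, where the $s_k$ are the singular values. For $f\in\mathcal F$, the function $S_Bf$ is within $C\varepsilon$ of

$$\sum_{s_k>\varepsilon}s_k^{-2}\,\langle f(t),S_B^*S_B\psi_k\rangle\,(S_B\psi_k)(x).$$

By assertion 2 there are at most $C\varepsilon^{-\eta}$ terms. The functions $S_B\psi_k$ form a tame family by assertion 1, and so do the functions $S_B^*S_B\psi_k$ by part (i). Weak tameness and Proposition 2.4(b),(d) finish the proof. ∎

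## 4. Solutions are tame

**Proposition 4.1.** *Let $u$ range over a bounded family in $L^2(Q\times\Omega)$, and suppose that*

$$u=GF(u)+g,\qquad F(v)=V(x)v+\beta|v|.$$

*The data may depend on $u$. Assume that $\beta$ is bounded, $V$ ranges over a tame family bounded in $L^\infty$, $g$ ranges over a tame family, and $F(u)$ ranges over a weakly tame family. Then the functions $u$ form a tame family.*

*Proof.* Fix $m$. For a cube $B$ of side $\delta\le2^{-m}$, put $B_i=2^iB$. For $0\le i<m$,

$$1_{B_i}u=1_{B_i}GF(1_{B_{i+1}}u)+h_i,\qquad h_i=S_{B_i}F(u)+1_{B_i}g.$$

By Proposition 3.1(ii), all the $h_i$ belong to one tame family. Define

$$w_m=0,\qquad w_i=1_{B_i}GF(w_{i+1})+h_i.$$

By Propositions 2.4(a) and 3.1(i), the functions $w_0$, for all $u$, $B$ and $\delta$, form a tame family $\mathcal W_m$. By (1.4),

$$\|1_Bu-w_0\|\le C_m\delta^{\alpha m}.$$

Sum over the at most $C\delta^{-N}$ cubes of a grid that meet $\Omega$. Then $u$ is within $C_m\delta^{\alpha m-N}$ of a sum of $C\delta^{-N}$ members of $\mathcal W_m$. Given $\eta$, take $\delta=\varepsilon^{\eta/N}$ and choose $m$ with $(\alpha m-N)\eta/N\ge1$. Proposition 2.4(d) applies. ∎

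Take $Q$ to be a point. It follows that the normalized solutions of (1.1), with $(a,b)$ bounded, form a tame family. In particular, every eigenfunction of $A_\mu$ is tame.

## 5. Proof of Theorem 2

### Step 1. Finite-dimensional reduction

Let $\phi_i$ be orthonormal eigenfunctions of $A=A_\mu$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Choose $d\ge1$ with $\lambda_{d+1}\ge4j+4$, and put

$$G^\perp=G-\sum_{i\le d}\lambda_i^{-1}\langle\cdot,\phi_i\rangle\phi_i.$$

This operator preserves tame families and has norm at most $1/(4j+4)$.

Let $n=d+2$ and $Q=[-2,2]^d\times[-j-1,j+1]^2$. For $t=(\xi,\lambda,\beta)\in Q$, the equation

$$u=\xi\cdot\phi+G^\perp f_{\lambda,\beta}(u),\qquad \xi\cdot\phi=\sum_{i\le d}\xi_i\phi_i,$$

has a unique solution $u(t)$, because its right side is a contraction with constant $1/2$. The map $t\mapsto u(t)$ is Lipschitz into $L^2$, and hence into $\mathcal X$. Moreover,

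$$Au(t)=f_{\lambda,\beta}(u(t))+e(t)\cdot\phi,\qquad e_i(t)=\lambda_i\xi_i-\langle f_{\lambda,\beta}(u(t)),\phi_i\rangle. \tag{5.1}$$

The map $e:Q\to\mathbb R^d$ is Lipschitz, say with constant $L$.

Every solution $u_*$ occurring in the definition of $\Sigma_j$ equals $u(t_*)$ for a point $t_*=(\xi_*,\lambda_*,\beta_*)$ with $e(t_*)=0$ and $1/2\le|\xi_*|\le1$. Let $T$ be the set of these points. Note that $B(t_*,1)\subset Q$ for $t_*\in T$.

### Step 2. The linearized inverse

For $t_*\in T$, put

$$V=\lambda_*+\beta_*\operatorname{sgn}u_*,\qquad R_V=(I-G^\perp V)^{-1}.$$

Here constants are regarded as functions on a fixed box containing $\Omega$. We have $\|R_V\|\le2$.

The functions $V$ form a tame family. Indeed, by (1.3), $\operatorname{sgn}u_*$ is within $C\sigma^{1/(2j)}$ of

$$\sigma^{-1}\big[u_*-(u_*-\sigma)^++(-u_*-\sigma)^+\big].$$

The functions $u_*$ form a tame family, so Proposition 2.4(a),(d) applies.

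We claim that if $g$ ranges over a tame family in $L^2(Q\times\Omega)$, then so does $R_Vg$, with $t_*$ also varying. The function $v=R_Vg$ satisfies

$$v=G(Vv)+g-\sum_{i\le d}\lambda_i^{-1}\langle Vv,\phi_i\rangle\phi_i. \tag{5.2}$$

Without parameters, the last sum is a bounded combination of the $\phi_i$. In that case the claim follows from Proposition 4.1.

With parameters, use that $VR_V$ is self-adjoint:

$$\langle Vv(t),\psi\rangle=\langle g(t),VR_V\psi\rangle.$$

If $\psi$ ranges over a tame family, so does $VR_V\psi$, by the case without parameters. Thus $Vv$ is weakly tame, by Proposition 2.4(b). In particular, the last sum in (5.2) is tame. Proposition 4.1 now proves the claim.

### Step 3. Approximation to arbitrary order

For $t_*\in T$ and $t\in Q$, define the Newton map

$$\mathcal T_t(v)=R_V\big[\xi\cdot\phi+G^\perp(f_{\lambda,\beta}(v)-Vv)\big].$$

It fixes $u(t)$. Put $u^{(k)}(t)=\mathcal T_t^{\,k}(u_*)$. Define $e^{(k)}(t)$ by the formula for $e$ in (5.1), with $u^{(k)}(t)$ in place of $u(t)$. By Step 2, for each fixed $k$ the components of $e^{(k)}$ form a tame family in $L^2(Q)$ as $t_*$ varies.

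Let $\rho$ be small and $|t-t_*|\le3\rho$. Then $\|u(t)-u_*\|\le C_1\rho$. For $v,v'$ in the closed ball of radius $C_1\rho$ about $u(t)$, put

$$Z=\{x\in\Omega:|u_*|\le|v-u_*|+|v'-u_*|\}.$$

By (1.3) and Chebyshev's inequality,

$$|Z|\le|\{x\in\Omega:|u_*|\le\sqrt\rho\}|+C\rho\le C\rho^{1/(2j)}.$$

Outside $Z$, the functions $v$, $v'$ and $u_*$ have the same sign. Therefore

$$|f_{\lambda,\beta}(v)-f_{\lambda,\beta}(v')-V(v-v')|\le C(\rho+1_Z)|v-v'|.$$

Since $\|G^\perp1_Z\|\le\|G1_Z\|$, estimate (1.4) shows that $\mathcal T_t$ contracts this ball with constant $C\rho^\gamma$, where $\gamma=\alpha/(2j)$. Consequently

$$|e(t)-e^{(k)}(t)|\le C_k\rho^{\gamma k}\qquad\text{for }|t-t_*|\le3\rho. \tag{5.3}$$

### Step 4. Paths of approximate solutions

Fix $\beta_0$ and define

$$\mathcal Z=\{t\in Q:\ |e(t)|\le(L+2)\varepsilon,\ \ |\beta-\beta_0|\le2\varepsilon,\ \ |\xi|\ge1/4\}.$$

We claim that *the values of $\lambda$ at the ends of a path of length $l$ in $\mathcal Z$ differ by at most $C(1+l)\varepsilon$.*

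Consider the $C^1$ function

$$\mathcal R(u)=\|u\|^{-2}\Big(\mathcal E(u,u)-\beta_0\int u|u|\Big)$$

on $\mathcal X\setminus\{0\}$. For $t\in\mathcal Z$, the function $u=u(t)$ satisfies $\|u\|\ge1/4$ and $Au=\lambda u+\beta_0|u|+\varrho$ with $\|\varrho\|\le C\varepsilon$. Hence $\mathcal R(u)=\lambda+O(\varepsilon)$, and

$$\mathcal R'(u)v=2\|u\|^{-2}\langle(\lambda-\mathcal R(u))u+\varrho,v\rangle=O(\varepsilon\|v\|).$$

Since $t\mapsto u(t)$ is Lipschitz, integration along the path proves the claim.

### Step 5. Counting

Fix $\eta<1/2$ and put $\rho=\varepsilon^\eta$. Cover $T$ by at most $C\varepsilon^{-n\eta}$ balls $B(t_*,\rho)$ with $t_*\in T$. We treat one such ball.

Put $K=(n+2)^2$ and choose $k$ with $\eta\gamma k\ge K$. By (5.3) and the tameness of $e^{(k)}$, there is a vector $g$ of $(r,\varepsilon^{-\eta})$-splines with

$$\|e-g\|_{L^2(B(t_*,3\rho))}\le C\varepsilon^K.$$

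The degree $r$ is independent of $\varepsilon$ and $t_*$.

Apply Lemma 2.3 to the cuts of $g$, with $\sigma=\varepsilon^{n+2}$. Then $|Q\setminus W|\le C\varepsilon^{n+1}$. If $t\in W\cap B(t_*,2\rho)$, then $g$ is polynomial on $B(t,\sigma)$. Equivalence of norms gives

$$|g(t)-e(t)|\le C\sigma^{-n/2}\|g(\cdot)-e(t)\|_{L^2(B(t,\sigma))}\le C(\sigma+\sigma^{-n/2}\varepsilon^K)\le\varepsilon. \tag{5.4}$$

It follows that $\mathcal Z$ contains the set

$$X=\{t\in W\cap B(t_*,2\rho):\ |g(t)|\le(L+1)\varepsilon,\ \ |\beta-\beta_0|\le2\varepsilon,\ \ |\xi|\ge1/4\}.$$

This set is a union of sign classes of at most $C\varepsilon^{-n\eta}$ polynomials of bounded degree.

Apply Lemma 2.2 to these polynomials, with accuracy $\varepsilon^{n+1}$ and exponent $\eta/(n+1)$. We obtain at most $C\varepsilon^{-(n+1)k_n\eta}$ cells of bounded degree, covering $Q$ up to measure $C\varepsilon^{n+1}$. Each cell is contained in $X$ or disjoint from it. By (2.2) and Step 4, $\lambda$ has oscillation at most $C\varepsilon$ on every cell contained in $X$.

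Now let $t'\in T\cap B(t_*,\rho)$ have its $\beta$-coordinate within $\varepsilon$ of $\beta_0$. The ball $B(t',\varepsilon)$ has measure comparable to $\varepsilon^n$, so it contains a point $t\in W$ lying in one of the cells. Since $e(t')=0$, we have $|e(t)|\le L\varepsilon$. Thus $t\in X$ by (5.4), and its cell is contained in $X$.

So the $\lambda$-coordinates of all such $t'$ lie in at most $C\varepsilon^{-(n+1)k_n\eta}$ intervals of length $C\varepsilon$. Summing over the balls, the part of $\Sigma_j$ with $|\beta-\beta_0|\le\varepsilon$ is covered by

$$C\varepsilon^{-(n+(n+1)k_n)\eta}$$

discs of radius $\varepsilon$. The dimension $n$ was fixed before $\eta$, and $\eta$ is arbitrary. This proves the covering estimate.

Summing over $O(1/\varepsilon)$ strips shows that $\Sigma_j$ has upper box dimension at most one. Finally, integrability of a negative power of $|u|$ implies (1.3) for all large $j$. This proves Theorem 2. ∎

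## 6. The sublevel estimate and proof of Theorem 1

**Proposition 6.1.** *Let $A=(-\Delta)^s$, $0<s\le1$, and let $R>0$. There is $j$ such that (1.3) holds for every normalized solution of (1.1) with $|a|,|b|\le R$.*

We use the frequency method of [GL], developed for convex boundaries in [AEK] and for fractional equations in [FF, DFV]. The inner variation in Step 2 is inspired by [RS]. We give the details because we need uniformity up to the boundary for a nonsmooth nonlinearity.

*Proof.* The solutions in question form a compact subset of $H^s(\mathbb R^N)\setminus\{0\}$. All constants below are uniform over this set. Write $f=f_{\lambda,\beta}$. It suffices to prove the estimate near each $p\in\overline\Omega$.

**Step 1. Local convexity and extension.** If $p\in\partial\Omega$, invert about the centre of an exterior ball tangent at $p$. The image of $\Omega$ lies in a ball and touches its boundary at the image of $p$. It is therefore strictly convex near that point.

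Take the centre of inversion as the origin. Since $f$ is positively homogeneous, the Kelvin transform $v(x)=|x|^{2s-N}u(x/|x|^2)$ solves $(-\Delta)^sv=|x|^{-4s}f(v)$. The transformation changes sublevel estimates only by constants.

Thus, for interior and boundary points alike, we may assume that $\Omega\cap B(p,4r_0)$ is convex and that

$$(-\Delta)^su=w(x)f(u)\quad\text{in }\Omega,$$

where $w$ is a fixed smooth function. The radius $r_0$ is small and fixed.

For $s<1$, let $U(x,y)$ be the Caffarelli–Silvestre extension [CS] to $y>0$, and put $dm=c_sy^{1-2s}dx\,dy$. For $s=1$, put $U=u$ and $dm=dx$. The measure $m$ is homogeneous of degree $D=N+2-2s$. With the usual constant $c_s$,

$$\int\nabla U\cdot\nabla\Psi\,dm=\int wf(u)\psi\,dx \tag{6.1}$$

for every $\Psi\in H^1(dm)$ of bounded support whose trace $\psi$ vanishes outside $\Omega$.

Move any point of $\Omega\cap B(p,r_0)$ to the origin. Let $B_r$ be the half ball in the extended space, or the ball if $s=1$. Let $S_r$ be its spherical boundary, with the weighted surface measure, and let $B'_r$ be the ball in $\mathbb R^N$. Put $q(u)=uf(u)$, so that $q'=2f$, and define

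$$E(r)=\int_{B_r}|\nabla U|^2dm,\qquad H(r)=\int_{S_r}U^2,\qquad I(r)=E(r)-\int_{B'_r}wq(u).$$

Testing (6.1) with radial cutoffs times $U$ gives, for almost every $r$,

$$I=\int_{S_r}UU_r,\qquad H'=\frac{D-1}rH+2I. \tag{6.2}$$

The scaled trace and Poincaré inequalities give, for $r\le r_0$ with $r_0$ small,

$$\int_{B'_r}u^2\le Cr^{2s}(E+H/r),\qquad E+H/r\le2(I+H/r). \tag{6.3}$$

If $s<1$, then $U$ is analytic in $y>0$ and does not vanish on any open set. If $s=1$, then $u$ does not vanish on any open subset of $\Omega$, by classical unique continuation for bounded potentials. Hence $H(r)>0$. Otherwise, testing with $U1_{B_r}$ would give $I(r)=0$, and (6.3) would force $U=0$ in $B_r$.

**Step 2. A Pohozaev inequality.** Let $\varphi\ge0$ be smooth, constant near zero and supported in $[0,r_0)$. For small $\tau>0$, put

$$U_\tau(X)=U\big(X+\tau\varphi(|X|)X\big),\qquad \Psi=U_\tau-U.$$

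By convexity, the trace $\psi$ of $\Psi$ vanishes outside $\Omega$. Let $J(U)=\int|\nabla U|^2dm-\int wq(u)$. Equation (6.1) and the Lipschitz bound on $f$ give

$$J(U_\tau)-J(U)\ge\int|\nabla\Psi|^2dm-C\|\psi\|^2\ge c\|\psi\|_{H^s}^2-C\|\psi\|^2\ge-C\|\psi\|_{H^{-1}}^2\ge-C\tau^2.$$

The third inequality is interpolation. The last follows by transferring the change of variables to an $H^1$ test function.

A change of variables shows that $J(U_\tau)$ is differentiable in $\tau$. Its derivative at zero is therefore nonnegative. With $r=|X|$, this reads

$$0\le\int\Big(\big[(2-D)\varphi-r\varphi'\big]|\nabla U|^2+2r\varphi'U_r^2\Big)dm+\int q(u)\big[(Nw+x\cdot\nabla w)\varphi+wr\varphi'\big]dx.$$

Let $\varphi$ tend to the indicator of $[0,r]$. For almost every $r<r_0$ we obtain

$$rI'\ge2r\int_{S_r}U_r^2+(D-2)I-C\int_{B'_r}u^2. \tag{6.4}$$

**Step 3. Doubling.** Put $\mathcal N=rI/H$. By (6.3), $\mathcal N\ge-1/2$. Equations (6.2)–(6.4) and Cauchy–Schwarz give

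$$\mathcal N'\ge-Cr^{2s-1}(\mathcal N+1).$$

So $(\mathcal N+1)e^{Cr^{2s}}$ is nondecreasing for a suitable $C$.

The integral of $U^2$ over $B_{r_0}\setminus B_{r_0/2}$ is a positive continuous function of the solution and of the centre in $\overline{\Omega\cap B(p,r_0)}$. By compactness it has a positive lower bound. Hence $H\ge c$ and $\mathcal N\le C$ at some radius in $(r_0/2,r_0)$. It follows that $\mathcal N\le C$ at all smaller radii.

Put $h(r)=(r^{1-D}H(r))^{1/2}$, so that $h'/h=\mathcal N/r$. For some fixed $K$ and all $r\le r_0/8$,

$$h(r)\ge cr^K,\qquad h(4r)\le Ch(r),\qquad E(4r)\le Cr^{D-2}h(r)^2. \tag{6.5}$$

**Step 4. Porosity.** We claim that there is $c>0$ with the following property. If $r<c$, $x\in B(p,r_0)$ and $B(x,4r)\subset\Omega$, then $B(x,r)$ contains a ball of radius $cr$ on which $|u|\ge c\,h(r)$. Here $h$ is computed with centre $x$.

Suppose this fails along a sequence $c\to0$. By (6.5), the functions $U(x+r\,\cdot)/h(r)$ are bounded in $H^1(B_4,dm)$ and have norm one on $S_1$. Since $|f(u)|\le C|u|$, they solve linear equations with potentials of size $O(r^{2s})$. They are therefore uniformly Hölder continuous on $\overline{B_2}$; for $s<1$ see [JLX, Section 2].

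A subsequence converges uniformly to a solution with zero potential that is not identically zero in $B_1$. Its trace cannot vanish on $B'_1$. This is immediate for $s=1$. For $s<1$, it holds because a solution of $\operatorname{div}(y^{1-2s}\nabla U)=0$ in $B_1$ with zero trace and zero conormal derivative on $B'_1$ vanishes identically [R, Section 2]. So the modulus of the limiting trace is bounded below on a small ball. This contradiction proves the claim.

Since $\partial\Omega$ is smooth, every small cube of side $r$ contains a ball of radius comparable to $r$ that lies either inside or outside $\Omega$. Combining this with the claim and (6.5), we find an integer $M\ge2$ with the following property. If a sufficiently small cube of side $r$ near $p$ is divided into $M^N$ equal cubes, then one of them misses

$$\{x\in\Omega:|u(x)|\le r^{K+1}\}.$$

Start with a cube of small fixed side $r_1$ centred at $p$, and subdivide $k$ times. The part of $\Omega$ in this cube where $|u|\le(r_1M^{-k})^{K+1}$ has measure at most $r_1^N(1-M^{-N})^k$. This is the required power bound. ∎

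*Proof of Theorem 1.* By Proposition 6.1, $\Sigma\cap[-R,R]^2\subset\Sigma_j$ for some $j$. Theorem 2 gives the covering estimate, and with it all the upper bounds on dimension. The set $\Sigma$ contains the line $b=\lambda_1$, so its dimension is exactly one. It is closed by compactness of $G$ and has measure zero, so it is nowhere dense. ∎

## 7. An abstract counterexample

Equation (1.1) has the form $u=G(bu^+-au^-)$, with $G$ compact, self-adjoint and nonnegative. These properties alone do not exclude an open set.

**Proposition 7.1.** *There are a finite measure $\nu$ and an orthogonal projection $P$ of $L^2(\nu)$ onto an eight-dimensional space of bounded functions such that $u=P(bu^+-au^-)$ has a nonzero solution for all $(a,b)$ in a nonempty open set.*

*Proof.* By Whitney [W], some $C^6$ function on $\mathbb R^7$ is nonconstant on an arc of critical points. Cutting it off, placing it in a hemisphere and extending oddly gives an odd $h\in C^6(S^7)$ whose critical values contain an interval $J$.

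Consider the integral operator on $S^7$ with kernel $(\xi\cdot\theta)|\xi\cdot\theta|$. It annihilates even functions. By the Funk–Hecke formula, it acts on spherical harmonics of odd degree $k$ by a fixed nonzero multiple of

$$\frac1{\Gamma(2-k/2)\,\Gamma(5+k/2)},$$

where $\Gamma$ is now Euler's function. These numbers are nonzero, with modulus comparable to $k^{-6}$. Since $h\in H^6(S^7)$, it is the image of an odd $m\in L^2(S^7)$.

Put $d\nu=(m+|m|-m_2+C)\,d\theta$, where $m_2$ is the degree-two spherical harmonic component of $|m|$ and $C>\sup|m_2|$. This measure is positive. For $u_\xi(\theta)=\xi\cdot\theta$ and some $c>0$,

$$\int u_\xi^2\,d\nu=c|\xi|^2,\qquad \int u_\xi|u_\xi|\,d\nu=h(\xi)\quad\text{if }|\xi|=1.$$

Let $P$ be the orthogonal projection onto $\{u_\xi:\xi\in\mathbb R^8\}$. At a critical point $\xi$ of $h$ with value $v$, the Lagrange multiplier rule gives $P|u_\xi|=(v/c)u_\xi$. Thus $u_\xi=P(\lambda u_\xi+\beta|u_\xi|)$ whenever $\lambda+\beta v/c=1$. As $v$ ranges over $J$, these lines fill a sector. ∎
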